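\documentclass{article}

\usepackage[totalwidth=450pt,totalheight=640pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\DIV}{\mathrm{DIV}}
\newcommand{\QR}{\mathrm{QR}}

\begin{document}

\title{Quantum Algorithms Need Superlinear Time or Linear Space\\ to Compute One Bit of a Quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ajtai \cite{Ajtai05} exhibited a polynomial time decision problem that no classical algorithm solves with linearly many input queries and sublinear memory. For quantum algorithms, superlinear query bounds have been available only for problems with \emph{many output bits}.

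We prove such a bound for \emph{one output bit}. A quantum algorithm with $S$ qubits needs $\Omega(n\log\log(n/S))$ queries to compute any fixed bit of a quotient in the field with $2^n$ elements, and the same holds for deciding quadratic residuosity modulo a prime of $n+1$ bits. With $O(n)$ queries and $o(n)$ qubits, the advantage over guessing is $2^{-\Omega(n)}$. This establishes the quantum counterpart of Ajtai's theorem.
\end{abstract}

\section{Introduction}

An algorithm that can store its input has no reason to read any part of it twice. A \emph{time-space tradeoff} says how much rereading is forced when memory is short. In the query model, time is the number of accesses to the input, and all other computation is free and nonuniform. A lower bound that exceeds the input length is then entirely due to the lack of memory.

Borodin and Cook \cite{BorodinCook82} introduced the standard method for proving tradeoffs: cut the computation into short segments, and show that each segment produces few correct outputs. The method says nothing about \emph{decision problems}, which have a single output bit. For these, a bound slightly above the input length was obtained by Beame, Jayram, and Saks \cite{BJS01}, and the first superlinear bound for a boolean function by Ajtai \cite{Ajtai05}. Beame, Saks, Sun, and Vee \cite{BSSV03} sharpened Ajtai's bound and extended it to randomized algorithms.

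For quantum algorithms, tradeoffs are known for sorting, for matrix problems, and for finding many collisions \cite{KSW07,HM23,BKW24,BHK26}. All these problems have long outputs. Aaronson \cite[Section~3]{Aaronson21} singled out this limitation, and suggested that decision problems would require new techniques.

Recent work shows that memory can matter for short outputs too. Hao, Huang, and Liu \cite{HHL26} give a problem with short output whose optimal query complexity cannot be attained in small space, and Gao, Ji, and Xie \cite{GJX26} show that a quantum query advantage can require space. In a different setting, diagonalization bounds the running time of uniform small space quantum algorithms for hard counting problems \cite{vMW12}. As far as we know, none of these results gives a superlinear query bound for a decision problem, so the question that Ajtai answered classically has remained open:
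\begin{quote}
\textit{Is there a polynomial time boolean function that no quantum algorithm computes with $O(n)$ queries and $o(n)$ qubits?}
\end{quote}
The classical proofs do not transfer. They look for variables that a segment leaves unread, whereas a single quantum query can touch every variable.

\paragraph{Contribution.} We answer the question affirmatively, with two natural functions: a bit of the quotient in the field $\F_{2^n}$, and quadratic residuosity modulo a prime.

For both functions, \emph{for every $k$ there is an $\varepsilon>0$ such that a quantum algorithm with $kn$ queries and $\varepsilon n$ qubits is correct on a random input with probability at most $1/2+2^{-\varepsilon n}$} (Theorem~\ref{th:main}). For fixed $k$ the space bound is optimal up to a constant factor, since $O(n)$ bits suffice to store the input. Letting $k$ grow gives the tradeoff $T=\Omega(n\log\log(n/S))$ between the number $T$ of queries and the number $S$ of qubits (Theorem~\ref{th:tradeoff}). The algorithms are unrestricted otherwise; in particular they may be nonuniform and make intermediate measurements.

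The construction resembles the one by which Bova \cite{Bova16} separated sentential decision diagrams from ordered binary decision diagrams. He splits the hidden weighted bit function into cases according to the Hamming weight of its input. Within a case the hidden address is a constant, and the cases are easy however the variables are ordered. He then tags the cases with fresh variables, so that they cannot be merged. Both steps have analogues in our lower bound.

Our case distinction is applied to the frequencies of a polynomial. A segment of a quantum computation is described by bounded polynomials of low degree \cite{BBCMW01}, and we split each of them according to the Hamming weight of the frequency. Within a case, flipping $m$ random input bits amounts to multiplication by a constant, whichever variables are involved. The flips can therefore be undone, at the price of a factor $2^m$ in norm (Proposition~\ref{prop:undo}). But the positions of the flips carry about $m\log(n/m)$ bits, far more than the $m$ bits we pay. These positions take over the role of the unread variables.

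Giving each segment its own flips, we reach a multiparty communication problem in which each segment misses one part of the input (Lemma~\ref{lemma:product}). The inequality of Babai, Nisan, and Szegedy \cite{BNS92} then reduces the lower bound to an estimate on the function alone. For division, the estimate comes from the fresh variables: the numerator tags distinct denominators with uncorrelated parities (Lemma~\ref{lemma:div}). For quadratic residuosity it comes from Weil's bound (Lemma~\ref{lemma:qr}).

Multiparty communication was used for classical tradeoffs already in \cite{BNS92}, for oblivious programs, and by Beame and Vee \cite{BeameVee02}, for inputs over large domains. A noise operator is also central to the recent quantum tradeoffs of Beame, Holman, and Kornerup \cite{BHK26} for sorting.

\paragraph{Organization.} Section~\ref{sect:back} fixes the model, states the two inequalities we borrow, and recalls the classical tradeoff (Theorem~\ref{th:classical}). Section~\ref{sect:main} treats first one polynomial, then products of polynomials, then the two functions, and ends with the quantum tradeoff (Theorem~\ref{th:main} and Theorem~\ref{th:tradeoff}). Section~\ref{sect:disc} contains consequences and open questions.

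\section{Background}\label{sect:back}

Logarithms are binary, and $[n]=\{1,\ldots,n\}$. We regard $\{0,1\}^n$ as a vector space over $\F_2$, with unit vectors $e_1,\ldots,e_n$, and write $|\alpha|$ for the Hamming weight of $\alpha$. Random choices are uniform unless a distribution is specified.

\paragraph{Polynomials.} Every $p\colon\{0,1\}^n\to\mathbb{R}$ has a unique expansion
$$p(y)=\sum_{\alpha\in\{0,1\}^n}\hat p(\alpha)(-1)^{\alpha\cdot y}\text{,}$$
and Parseval's identity states that $\E_y p(y)^2=\sum_\alpha\hat p(\alpha)^2$; see \cite[Chapter~1]{ODonnell14}. We call the $\alpha$'s \emph{frequencies}. The \emph{degree} of $p$ as a multilinear real polynomial is the largest weight of a frequency with $\hat p(\alpha)\neq0$.

We say that $p$ is \emph{light} if it takes values in $[-1,1]$ and has degree at most $n/4$.

\paragraph{Quantum Algorithms.} A \emph{quantum algorithm with $T$ queries and $S$ qubits} acts on a memory of $S$ qubits, which includes an index register and an answer qubit. On input a bit string $x$, a \emph{query} applies the unitary
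$$|j,b,w\rangle\mapsto|j,b\oplus x_j,w\rangle\text{,}$$
where $x_j=0$ if $j$ is out of range. The algorithm starts in a fixed state $\rho_0$ and performs $T$ steps. Each step is a query followed by a channel (a completely positive trace preserving map) on the memory. The channels may depend on the step but not on $x$. The output is obtained by measuring the first qubit.

Since the channels are arbitrary, the model includes measurements, random choices, and unlimited workspace between two queries. Whatever is kept across a query, classical or quantum, counts towards $S$.

The \emph{bias} of the algorithm on an input is the probability of output $0$ minus the probability of output $1$. If $\beta$ is the bias and $G$ is a boolean function, then the algorithm agrees with $G$ on a random input with probability
\begin{equation}\label{eq:success}
\frac12+\frac12\E_x\,(-1)^{G(x)}\beta(x)\text{.}
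\end{equation}

We need a single property of quantum algorithms. It combines the usual cutting into segments with the polynomial method of Beals et al.\ \cite{BBCMW01}.

\begin{fact}\label{fact:cut}
Let $k\geq1$ and $n\geq8$ be integers, and let $r=16k$. Consider a quantum algorithm with at most $kn$ queries and $S$ qubits. Let $\beta(y)$ be its bias as a function of $n$ of the input bits, the other input bits (if any) being fixed. Then $\beta$ is a sum of $4^{rS}$ products, each of $r$ light functions.
\end{fact}
\begin{proof}
As $\lfloor n/8\rfloor\geq n/16$, the steps can be divided into $r$ consecutive, possibly empty, segments of at most $n/8$ steps. Let $\Psi^y_i$ be the channel performed by segment $i$, and let $\rho_i=\Psi_i^y(\rho_{i-1})$.

The $4^S$ Pauli matrices on $S$ qubits are Hermitian, with operator norm $1$ and trace norm $2^S$, and every matrix $M$ equals $2^{-S}\sum_\sigma\tr(\sigma M)\sigma$. For Pauli matrices $\sigma$ and $\tau$ put
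$$p_i^{\sigma,\tau}(y)=2^{-S}\tr\bigl(\tau\,\Psi_i^y(\sigma)\bigr)\text{.}$$
A channel maps Hermitian matrices to Hermitian matrices without increasing their trace norm, so this number lies in $[-1,1]$. The entries of the query unitary have degree at most $1$ in $y$, so each step raises the degree of the matrix entries by at most $2$. Hence $p_i^{\sigma,\tau}$ is light.

We have $\tr(\tau\rho_i)=\sum_\sigma\tr(\sigma\rho_{i-1})\,p_i^{\sigma,\tau}(y)$. Taking for $\sigma_r$ the Pauli matrix $Z$ on the first qubit, we get
$$\beta(y)=\tr(\sigma_r\rho_r)=\sum_{\sigma_0,\ldots,\sigma_{r-1}}\tr(\sigma_0\rho_0)\prod_{i=1}^r p_i^{\sigma_{i-1},\sigma_i}(y)\text{.}$$
The constant $\tr(\sigma_0\rho_0)$ lies in $[-1,1]$ and can be absorbed in the first factor.
\end{proof}

\paragraph{Two Inequalities.} The first inequality underlies the multiparty lower bounds of Babai, Nisan, and Szegedy \cite{BNS92}; see also \cite{Raz00,ViolaWigderson08}. We recall the proof because our distributions are not uniform.

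\begin{fact}\label{fact:bns}
Let $u_1,\ldots,u_r$ be independent random variables with finite ranges and arbitrary distributions, where $r\geq1$. Let $G,\phi_1,\ldots,\phi_r$ be real functions of $u_1,\ldots,u_r$ such that $|\phi_i|\leq1$ and $\phi_i$ does not depend on $u_i$. Then
$$\Bigl|\E\,G\prod_{i=1}^r\phi_i\Bigr|^{2^r}\leq\E\prod_{\omega\in\{0,1\}^r}G(u_1^{\omega_1},\ldots,u_r^{\omega_r})\text{,}$$
where $u_i^0$ and $u_i^1$ are distributed as $u_i$, and all $2r$ of them are independent.
\end{fact}
\begin{proof}
By Cauchy--Schwarz,
$$\Bigl|\E\,G\prod_{i\leq r}\phi_i\Bigr|^2\leq\E_{u_1,\ldots,u_{r-1}}\Bigl(\E_{u_r}G\prod_{i<r}\phi_i\Bigr)^2=\E_{u_r^0,u_r^1}\ \E_{u_1,\ldots,u_{r-1}}G'\prod_{i<r}\phi'_i\text{,}$$
where $G'=G(\cdot,u_r^0)\,G(\cdot,u_r^1)$ and $\phi'_i=\phi_i(\cdot,u_r^0)\,\phi_i(\cdot,u_r^1)$. For $r=1$ this is the statement. For $r>1$, raise both sides to the power $2^{r-1}$, move the power inside the outer expectation by convexity, and apply induction.
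\end{proof}

The second is Weil's bound \cite[Theorem~5.41]{LidlNiederreiter97}, which is used only for quadratic residuosity. For an odd prime $P$, let $\chi$ be the quadratic character of $\F_P$. It is $1$ on nonzero squares, $-1$ on nonsquares, and $0$ at $0$.

\begin{theorem}[Weil]\label{th:weil}
If $Q\in\F_P[X]$ is monic of degree $d$ and has a simple root, then $\bigl|\sum_{s\in\F_P}\chi(Q(s))\bigr|\leq d\sqrt P$.
\end{theorem}

\paragraph{Classical Tradeoff.} The classical version of our model is the branching program, whose time is its length and whose space is the logarithm of its size. We quote the following for comparison only \cite{Ajtai05,BSSV03}.

\begin{theorem}[Ajtai; Beame, Saks, Sun, and Vee]\label{th:classical}
There is a polynomial time family of boolean functions such that deterministic branching programs computing its member of arity $n$ in time $T$ and space $S$ satisfy
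$$T=\Omega\Bigl(n\sqrt{\log(n/S)/\log\log(n/S)}\Bigr)\text{.}$$
\end{theorem}

In particular, linear time forces linear space. It is this conclusion that we extend to quantum algorithms.

\section{Superlinear Tradeoff}\label{sect:main}

By Fact~\ref{fact:cut}, it suffices to find a function having exponentially small correlation with every product of $r$ light functions. Throughout this section $r$, $m$, and $n$ are positive integers, and
\begin{equation}\label{eq:param}
m\leq 2^{-7\cdot4^r}n\text{,}\qquad \theta=2^{-3m4^r}\text{.}
\end{equation}
Since $2^{7t}\geq128t$ for $t\geq1$, the assumption on $m$ gives
\begin{equation}\label{eq:easy}
(8m/n)^{m/2}\leq\theta\text{,}\qquad 2^{-n/32}\leq\theta\text{,}\qquad 2rm\leq n/8\text{.}
\end{equation}

\paragraph{Hidden Weight.} A \emph{flip} is a random vector
$$u=e_{j_1}+\cdots+e_{j_m}\text{,}$$
where $j_1,\ldots,j_m$ are independent and uniform in $[n]$. We need two properties of flips. The first is that they are hard to predict.

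\begin{fact}\label{fact:spread}
If $u$ is a flip and $v\in\{0,1\}^n$, then $\Pr[u=v]\leq\theta$.
\end{fact}
\begin{proof}
We may assume $|v|\leq m$. Call $l\in[m]$ \emph{old} if $j_l$ lies in the support of $v$ or in $\{j_1,\ldots,j_{l-1}\}$. Whatever the earlier choices, $l$ is old with probability at most $2m/n\leq1$. If $u=v$, then every position outside the support of $v$ is chosen an even number of times, so at least $m/2$ indices are old. A union bound over the sets of $\lceil m/2\rceil$ indices gives $\Pr[u=v]\leq2^m(2m/n)^{m/2}$, which is at most $\theta$ by (\ref{eq:easy}).
\end{proof}

The second is that their effect on a light function can be undone cheaply. For $h\colon\{0,1\}^n\to\mathbb{R}$ let
$$(\N h)(y)=\E_u h(y+u)\text{,}$$
where $u$ is a flip. The operator $\N$ multiplies the coefficient of the frequency $\alpha$ by
\begin{equation}\label{eq:cases}
\E_u(-1)^{\alpha\cdot u}=\Bigl(\E_j(-1)^{\alpha_j}\Bigr)^m=\sum_{w=0}^n E^w_n(\alpha)\Bigl(1-\frac{2w}{n}\Bigr)^m\text{,}
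\end{equation}
where, in the notation of \cite{Bova16}, $E_n^w(\alpha)$ is $1$ if $|\alpha|=w$ and $0$ otherwise. The right-hand side is an exhaustive and exclusive case distinction on the weight of $\alpha$, with a constant in each case. We invert it case by case.

\begin{proposition}\label{prop:undo}
Let $p$ be light and let $B>0$. There is a function $h\colon\{0,1\}^n\to[-B,B]$ such that
$$\E_y|p(y)-(\N h)(y)|\leq4^m/B\text{.}$$
\end{proposition}
\begin{proof}
For $0\leq w\leq n/4$ let $p^{(w)}(y)=\sum_{|\alpha|=w}\hat p(\alpha)(-1)^{\alpha\cdot y}$, so that $p=\sum_w p^{(w)}$. Put
$$g=\sum_{0\leq w\leq n/4}\Bigl(1-\frac{2w}n\Bigr)^{-m}p^{(w)}\text{.}$$
Then $\N g=p$ by (\ref{eq:cases}). The factors in the sum are at most $2^m$, so Parseval's identity gives $\E g^2\leq4^m\E p^2\leq4^m$.

Let $h(y)=g(y)$ if $|g(y)|\leq B$, and $h(y)=0$ otherwise. Then $|g-h|\leq g^2/B$ everywhere. Since $y+u$ is uniform when $y$ is,
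$$\E|p-\N h|=\E|\N(g-h)|\leq\E|g-h|\leq4^m/B\text{.}\qedhere$$
\end{proof}

\paragraph{Products of Light Functions.} Let $v_1,\ldots,v_r$ be independent, each the sum of two independent flips, and let $z\in\{0,1\}^n$ be uniform and independent of them. For $f\colon\{0,1\}^n\to[-1,1]$ define
\begin{equation}\label{eq:gamma}
\Gamma(f)=\E_{z,v_1,\ldots,v_r}\ \prod_{I\subseteq[r]}f\Bigl(z+\sum_{i\in I}v_i\Bigr)\text{.}
\end{equation}
This is the average that defines the Gowers norm of order $r$, with sparse directions in place of uniform ones.

For nonempty $I\subseteq[r]$, fixing all the flips in $\sum_{i\in I}v_i$ but one shows, by Fact~\ref{fact:spread}, that the sum vanishes with probability at most $\theta$. Hence
\begin{equation}\label{eq:dependent}
\Pr[v_1,\ldots,v_r\text{ are linearly dependent}]\leq2^r\theta\text{.}
\end{equation}

We now apply Proposition~\ref{prop:undo} to all the factors of a product. An approximation $\N h$ may be very large on a few inputs, and so may magnify the errors made on the other factors. For this reason we replace the factors one at a time, making each approximation accurate enough to compensate for the size of all the earlier ones.

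\begin{lemma}\label{lemma:product}
Let $f\colon\{0,1\}^n\to[-1,1]$ and let $p_1,\ldots,p_r$ be light. Then $\Gamma(f)\geq0$ and
$$\Bigl|\E_y f(y)\prod_{i=1}^rp_i(y)\Bigr|\leq r2^{-m}+2^{3m(2^r-1)}\,\Gamma(f)^{1/2^r}\text{.}$$
\end{lemma}
\begin{proof}
Let $B_i=2^{3m2^{i-1}}$ for $i\in[r]$, so that
\begin{equation}\label{eq:B}
B_1\cdots B_{i-1}=2^{-3m}B_i\qquad\text{and}\qquad B_1\cdots B_r=2^{3m(2^r-1)}\text{.}
\end{equation}
Let $h_i$ be the function given by Proposition~\ref{prop:undo} for $p_i$ and $B_i$. We have
$$\prod_{i=1}^rp_i-\prod_{i=1}^r\N h_i=\sum_{i=1}^r\Bigl(\prod_{l<i}\N h_l\Bigr)(p_i-\N h_i)\Bigl(\prod_{l>i}p_l\Bigr)\text{.}$$
As $|\N h_l|\leq B_l$ and $|p_l|\leq1$, the expected absolute value of the $i$th summand is at most $B_1\cdots B_{i-1}\cdot4^m/B_i=2^{-m}$. Therefore
\begin{equation}\label{eq:replace}
\Bigl|\E f\prod_{i=1}^rp_i\Bigr|\leq r2^{-m}+\Bigl|\E f\prod_{i=1}^r\N h_i\Bigr|\text{.}
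\end{equation}

Let $u_1,\ldots,u_r$ be independent flips, independent of $y$, and put $x=y+u_1+\cdots+u_r$. Then $x$ is uniform and independent of $u_1,\ldots,u_r$, and
$$\E f\prod_{i=1}^r\N h_i=\E_{y,u_1,\ldots,u_r}f(y)\prod_{i=1}^rh_i(y+u_i)=B_1\cdots B_r\cdot\E_x c(x)\text{,}$$
where
$$c(x)=\E_{u_1,\ldots,u_r}f\Bigl(x+\sum_{l=1}^ru_l\Bigr)\prod_{i=1}^r\frac1{B_i}\,h_i\Bigl(x+\sum_{l\neq i}u_l\Bigr)\text{.}$$
For fixed $x$, the $i$th factor of the last product is bounded by $1$ and does not depend on $u_i$. By convexity and Fact~\ref{fact:bns},
$$\bigl|\E_xc(x)\bigr|^{2^r}\leq\E_x|c(x)|^{2^r}\leq\E\prod_{\omega\in\{0,1\}^r}f\Bigl(x+\sum_{i=1}^ru_i^{\omega_i}\Bigr)=\Gamma(f)\text{.}$$
The equality follows by setting $v_i=u_i^0+u_i^1$ and $z=x+\sum_iu_i^0$. Thus $\Gamma(f)\geq0$, and the bound follows from (\ref{eq:B}) and (\ref{eq:replace}).
\end{proof}

It remains to find functions for which $\Gamma$ is not much larger than $\theta$.

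\paragraph{Division.} Identify $\{0,1\}^n$ with the field $\F_{2^n}$ through any basis over $\F_2$, and set $0^{-1}=0$. Let $\lambda\colon\F_{2^n}\to\F_2$ be any nonzero linear map, for instance a coordinate. We consider the boolean function of $2n$ variables
$$\DIV_n(a,y)=\lambda(ay^{-1})\text{,}$$
which is computable in polynomial time in the usual polynomial basis. Put $f_a(y)=(-1)^{\DIV_n(a,y)}$.

The variables $a$ act as tags: each value of $y$ selects its own parity of them. Distinct parities are uncorrelated, because
\begin{equation}\label{eq:orth}
\E_a(-1)^{\lambda(ac)}=\begin{cases}1&\text{if }c=0\text{,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Placing the coefficients of a hard function in the input is also a feature of Ajtai's construction \cite{Ajtai05}. The fact about sums of inverses in the next proof is known; see Carlet \cite{Carlet25}.

\begin{lemma}\label{lemma:div}
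$\E_a\Gamma(f_a)\leq2^{r+1}\theta$.
\end{lemma}
\begin{proof}
By (\ref{eq:gamma}) and (\ref{eq:orth}), $\E_a\Gamma(f_a)$ is the probability that
\begin{equation}\label{eq:vanish}
\sum_{I\subseteq[r]}\Bigl(z+\sum_{i\in I}v_i\Bigr)^{-1}=0\text{.}
\end{equation}
Let $V$ be the span of $v_1,\ldots,v_r$ over $\F_2$. We show that (\ref{eq:vanish}) fails whenever the $v_i$ are linearly independent and $z\notin V$.

Let $L(X)=\prod_{v\in V}(X+v)$. As $V$ is a group under addition, the derivative $L'$ takes the same nonzero value $\prod_{v\in V\setminus\{0\}}v$ at every point of $V$. Its degree is less than $|V|$, so $L'$ is a nonzero constant. The sum in (\ref{eq:vanish}) equals $L'(z)/L(z)$, and hence is nonzero.

By (\ref{eq:dependent}) and (\ref{eq:easy}), the probability of (\ref{eq:vanish}) is thus at most $2^r\theta+2^{r-n}\leq2^{r+1}\theta$.
\end{proof}

\paragraph{Quadratic Residuosity.} With Weil's bound, the tags can be dispensed with. Let $P$ be any prime with $2^n<P<2^{n+1}$, and let $\langle y\rangle=\sum_jy_j2^{j-1}$ be the integer encoded by $y\in\{0,1\}^n$. The boolean function $\QR_P(y)$ is $1$ if and only if $\langle y\rangle$ is a square modulo $P$. Put $f_P(y)=\chi(\langle y\rangle)$.

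The quadratic character of a sum is one of the hard functions in \cite{BNS92}. Our shifts are bitwise and not modular, so we need a different estimate. We obtain it by taking moments of shifted character sums, a device that goes back to Davenport and Erd\H{o}s \cite{DavenportErdos52}.

\begin{lemma}\label{lemma:qr}
$\Gamma(f_P)\leq2^{r+2}\theta$.
\end{lemma}
\begin{proof}
Let $R=2^r$. Fix linearly independent values of $v_1,\ldots,v_r$, with span $V$. By (\ref{eq:dependent}) and (\ref{eq:easy}), it is enough to show that
\begin{equation}\label{eq:qr-goal}
\Bigl|\E_z\prod_{v\in V}f_P(z+v)\Bigr|\leq3R\,2^{-n/32}\text{.}
\end{equation}

Let $W$ be the union of the supports of the $v_i$; then $|W|\leq2rm\leq n/8$. Partition $[n]\setminus W$ into $W_1$ and $W_2$ with $|W_2|=\lceil n/4\rceil$, so that $|W_1|\geq5n/8-1$. Let $A_1$ and $A_2$ be the sets of integers encoded by the vectors supported in $W_1$ and in $W_2$, respectively.

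Fix the bits of $z$ in $W$ arbitrarily. Then $\langle z+v\rangle=s+t+c_v$, where $s\in A_1$ and $t\in A_2$ are uniform and independent, and $c_v$ is encoded by the part of $z+v$ in $W$. The $R$ integers $c_v$ are distinct and lie in $[0,2^n)$, so they are distinct modulo $P$. The same holds for the elements of $A_1$, and for those of $A_2$. Let
$$\mu=\E_{s\in A_1}\E_{t\in A_2}\prod_{v\in V}\chi(s+t+c_v)\text{.}$$
By convexity, and extending a sum of fourth powers from $A_1$ to $\F_P$,
\begin{equation}\label{eq:fourth}
\mu^4\leq\frac1{|A_1|}\ \E_{t_1,\ldots,t_4\in A_2}\ \sum_{s\in\F_P}\chi\Bigl(\prod_{l=1}^4\prod_{v\in V}(s+t_l+c_v)\Bigr)\text{.}
\end{equation}

Say that distinct $l,l'\in[4]$ are \emph{linked} if $t_l+c_v\equiv t_{l'}+c_{v'}\pmod P$ for some $v,v'\in V$. If some $l$ is linked to no other index, the polynomial in (\ref{eq:fourth}) has a simple root, and the inner sum is at most $4R\sqrt P$ by Theorem~\ref{th:weil}.

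Otherwise at least two of the six pairs are linked. Given $t_l$, the index $l'$ is linked to $l$ with probability at most $R^2/|A_2|$. Two distinct pairs share at most one index, so both are linked with probability at most $R^4/|A_2|^2$. This case therefore has probability at most $15R^4/|A_2|^2$, and in it we bound the inner sum by $P$.

Using $P<2^{n+1}$, $|A_2|^2\geq2^{n/2}$, and $|A_1|\geq2^{5n/8-1}$, we conclude that
$$\mu^4\leq\frac{4R\sqrt P+15R^4P/|A_2|^2}{|A_1|}\leq\frac{36R^4\,2^{n/2}}{2^{5n/8-1}}=72R^4\,2^{-n/8}\text{.}$$
Thus $|\mu|\leq3R\,2^{-n/32}$, and averaging over the bits of $z$ in $W$ gives (\ref{eq:qr-goal}).
\end{proof}

\paragraph{Time vs Space.} We can now put the pieces together.

\begin{theorem}\label{th:main}
Let $k\geq1$ be an integer and let $\varepsilon=2^{-2^{32k+3}}$. A quantum algorithm with at most $kn$ queries and at most $\varepsilon n$ qubits agrees with $\DIV_n$ on a random input with probability at most $1/2+2^{-\varepsilon n}$. The same holds for $\QR_P$, for every prime $P$ with $2^n<P<2^{n+1}$.
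\end{theorem}
\begin{proof}
Let $S$ be the number of qubits. Then $1\leq S\leq\varepsilon n$, and in particular $n\geq8$. Put $r=16k$, so that $\varepsilon=2^{-8\cdot4^r}$, and put $m=\lfloor2^{-7\cdot4^r}n\rfloor$. Then (\ref{eq:param}) holds, and
$$m\geq2^{4^r}\varepsilon n-1\geq(3r+1)\varepsilon n\text{.}$$

For $\gamma\geq0$ define
$$\Delta(\gamma)=4^{rS}\Bigl(r2^{-m}+2^{3m(2^r-1)}\gamma^{1/2^r}\Bigr)\text{.}$$
The function $\Delta$ is increasing and concave. Since $(2^{r+2}\theta)^{1/2^r}\leq4\cdot2^{-3m2^r}$ and $4\cdot2^{-3m}\leq2^{-m}$,
\begin{equation}\label{eq:delta}
\Delta(2^{r+2}\theta)\leq4^{rS}(r+1)2^{-m}\leq2^{3r\varepsilon n-m}\leq2^{-\varepsilon n}\text{.}
\end{equation}
Moreover, applying Lemma~\ref{lemma:product} to each of the products in Fact~\ref{fact:cut}, we have
\begin{equation}\label{eq:general}
\bigl|\E_yf(y)\beta(y)\bigr|\leq\Delta(\Gamma(f))
\end{equation}
for every $f\colon\{0,1\}^n\to[-1,1]$ and every $\beta$ as in that fact.

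For $\DIV_n$, let $\beta_a(y)$ be the bias on input $(a,y)$. We apply (\ref{eq:general}) for each fixed $a$, and then use concavity, Lemma~\ref{lemma:div}, and (\ref{eq:delta}):
\begin{equation}\label{eq:div-final}
\bigl|\E_{a,y}f_a(y)\beta_a(y)\bigr|\leq\E_a\Delta(\Gamma(f_a))\leq\Delta\bigl(\E_a\Gamma(f_a)\bigr)\leq2^{-\varepsilon n}\text{.}
\end{equation}

For $\QR_P$, we have $(-1)^{\QR_P(y)}=-f_P(y)$ for all $y\neq0$. Hence (\ref{eq:general}), Lemma~\ref{lemma:qr}, and (\ref{eq:delta}) give
$$\bigl|\E_y(-1)^{\QR_P(y)}\beta(y)\bigr|\leq2^{-\varepsilon n}+2^{-n}\leq2\cdot2^{-\varepsilon n}\text{.}$$
In both cases the statement follows from (\ref{eq:success}).
\end{proof}

Nothing in the proof requires $k$ to be constant, and so we obtain the tradeoff.

\begin{theorem}\label{th:tradeoff}
Suppose that a quantum algorithm with $T$ queries and $S<n$ qubits computes $\DIV_n$, or $\QR_P$ for a prime $2^n<P<2^{n+1}$, with probability at least $2/3$ on every input, or just on a random input. Then
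$$T\geq\frac n{32}\bigl(\log\log(n/S)-35\bigr)\text{.}$$
In particular, $S=o(n)$ implies $T=\omega(n)$, and $S\leq n^{1-\Omega(1)}$ implies $T=\Omega(n\log\log n)$.
\end{theorem}
\begin{proof}
Let $k=\lfloor T/n\rfloor+1$, and let $\varepsilon$ be as in Theorem~\ref{th:main}. Suppose that $S\leq\varepsilon n$. Then $n\geq8$, so the index register alone gives $\varepsilon n\geq S\geq3$. The success probability is then at most $1/2+1/8<2/3$, a contradiction. Hence $n/S<1/\varepsilon$, that is, $\log\log(n/S)<32k+3\leq32T/n+35$.
\end{proof}

\section{Discussion}\label{sect:disc}

For one bit of a quotient, and for quadratic residuosity, a quantum algorithm with linearly many queries needs memory proportional to the length of its input. Quantum mechanics enters the proof only through Fact~\ref{fact:cut}. The remaining argument concerns products of bounded polynomials, and it never asks which variables a segment reads, because the case distinction (\ref{eq:cases}) is symmetric in the variables. Since a nonzero residue is a square exactly when its discrete logarithm is even, the bounds also apply to the least significant bit of the discrete logarithm modulo $P$.

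The exponentially small advantage in Theorem~\ref{th:main} has two further consequences. Fix $k$ and $\varepsilon$ as in that theorem, and let $n$ be large.

First, postselection on an event of probability $2^{-\varepsilon n/2}$ does not help. Suppose that an algorithm with $kn$ queries and $\varepsilon n$ qubits gives an answer with at least this probability, and is correct with probability $2/3$ when it does. Tossing a coin when there is no answer yields an advantage of at least $2^{-\varepsilon n/2}/6$, which the theorem excludes.

Second, division gives an unconditional pseudorandom generator with linear stretch against these algorithms. Let $G(a,y)$ consist of the first $\ell=\lfloor\varepsilon n/2\rfloor$ bits of $ay^{-1}$, and let $\beta(a,y,w)$ be the bias of an algorithm with $kn$ queries and $\varepsilon n$ qubits on inputs of $2n+\ell$ bits. Expanding the indicator of $G(a,y)=w$ in parities gives
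$$\E_{a,y}\beta(a,y,G(a,y))-\E_{a,y,w}\beta(a,y,w)=\sum_{0\neq\eta\in\{0,1\}^\ell}\E_w\,(-1)^{\eta\cdot w}\E_{a,y}(-1)^{\eta\cdot G(a,y)}\beta(a,y,w)\text{.}$$
Each $\eta\cdot G(a,y)$ is $\DIV_n$ for some nonzero $\lambda$, and (\ref{eq:div-final}) applies for each fixed $w$. The difference is therefore at most $2^{\ell-\varepsilon n}\leq2^{-\varepsilon n/2}$ in absolute value.

\paragraph{Questions.} Our bound grows more slowly than the classical one in Theorem~\ref{th:classical}. The proof loses a factor $2^r$ in the exponent twice, once in the thresholds (\ref{eq:B}) and once in Fact~\ref{fact:bns}, and both losses must be covered by $\log(n/m)$. Can they be avoided, so as to give $\Omega(n\log^c(n/S))$ queries for some $c>0$?

Our argument gives no tradeoff for the collision problem or for element distinctness, the two problems named in \cite[Section~3]{Aaronson21}. It relies on exponentially small correlation with algorithms making linearly many queries, whereas those problems can be solved with sublinearly many. We do not know whether undoing flips is of any use in that range.

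\end{document}
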